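\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mis}{\textsc{MIS}}
\newcommand{\Solve}{\textsc{Solve}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cost}{cost}

\title{Maximum Stable Set is FPT without long induced paths,\\ and without a blown-up $P_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for every fixed $\ell$, one can decide in time $2^{O(k)}n^{O(1)}$ whether an $n$-vertex graph with no induced $\ell$-vertex path has an independent set of size $k$. To our knowledge, fixed-parameter tractability was known only for $\ell\leqslant 6$. We also give, for every fixed $t$, an FPT algorithm in $P(t,t,t,t)$-free graphs, where $P(t,t,t,t)$ is the four-vertex path with each vertex replaced by a clique of size $t$. This extends the algorithm of Bonnet, Bousquet, Thomass\'e and Watrigant for $P(1,t,t,t)$-free graphs and proves the first of their two conjectures. The second one allows any length $\ell$ and any clique size $t$. Our results establish it whenever $t=1$ or $\ell\leqslant 4$. Both algorithms are deterministic.
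\end{abstract}

\section{Introduction}

In \textsc{Maximum Independent Set} (\mis), we are given an $n$-vertex graph and an integer $k$, and we look for $k$ pairwise non-adjacent vertices, that is, for an \emph{independent} or \emph{stable} set of size $k$. The problem is $W[1]$-hard~\cite{DF}, so an FPT algorithm, one with running time $f(k)n^{O(1)}$, is not expected in general graphs. We study it in \emph{$H$-free} graphs, which exclude a fixed graph $H$ as an induced subgraph.

\paragraph{Classical and parameterized complexity in $H$-free graphs.}
Alekseev~\cite{Ale} proved that \mis{} is NP-hard in $H$-free graphs unless every component of $H$ is a path or a subdivided claw. For the path $P_\ell$ on $\ell$ vertices, polynomial algorithms are known for $\ell=5$~\cite{LVV} and $\ell=6$~\cite{GKPP}. For every $\ell$, Gartland and Lokshtanov~\cite{GL} found a quasi-polynomial algorithm, which was then simplified~\cite{PPR} and extended to subdivided claws~\cite{GLMPPR}. Polynomial algorithms for longer paths need a second restriction. Examples are $P_7$-free graphs of bounded clique number~\cite{CCKPR}, and $P_\ell$-free graphs that also exclude an induced biclique~\cite{HS,CR}. A quasi-polynomial bound does not imply an FPT one, and we are not aware of an earlier FPT algorithm even for $P_7$-free graphs.

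In the parameterized setting more graphs $H$ may be tractable. The candidates left by the hardness results of~\cite{BBCTW} resemble paths and subdivided claws whose vertices are blown up into cliques. Let $P(a_1,\dots,a_\ell)$ consist of disjoint cliques of sizes $a_1,\dots,a_\ell$, with all edges between consecutive cliques and no edges between the other pairs. Write $P_\ell(t)$ when all $a_i$ equal $t$. Bonnet, Bousquet, Thomass\'e and Watrigant~\cite{BBTW} proved that \mis{} is FPT in $P(1,t,t,t)$-free graphs, and made two conjectures.

\begin{conjecture}[\cite{BBTW}]\label{conj:four}
For each $t$, \mis{} is FPT on the class of $P(t,t,t,t)$-free graphs.
\end{conjecture}

\begin{conjecture}[\cite{BBTW}]\label{conj:all}
For each $\ell$ and $t$, \mis{} is FPT on the class of $P_\ell(t)$-free graphs.
\end{conjecture}

We prove Conjecture~\ref{conj:all} for $t=1$ and every $\ell$, and we prove Conjecture~\ref{conj:four}.

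\begin{theorem}\label{thm:path}
For every fixed $\ell$, \mis{} can be solved in time $2^{O(k)}n^{O(1)}$ in $P_\ell$-free graphs.
\end{theorem}

\begin{theorem}\label{thm:four}
For every fixed $t$, \mis{} can be solved in time $f(k)n^{O(t^2)}$ in $P(t,t,t,t)$-free graphs, for a computable function $f$.
\end{theorem}

In particular, \mis{} is polynomial in $P_\ell$-free graphs when $k=O(\log n)$. The hidden constants in Theorem~\ref{thm:path} depend on $\ell$ and are very large. We do not settle Conjecture~\ref{conj:all} when $\ell\geqslant5$ and $t\geqslant2$. The induced paths built in the proof of Theorem~\ref{thm:path} pass through vertices of the solution, and we do not know how to replace those by cliques.

\paragraph{Separators with short descriptions.}
Call a vertex set \emph{cheap} for an independent set $S$ if it has a description of $O(k+\log n)$ bits, of a form specified later, and contains $O(1)$ vertices of $S$. We show that for every $S$, a $P_\ell$-free graph has a tree decomposition whose bags lie in cheap sets. The algorithm is a dynamic program over all short descriptions, and never computes the decomposition.

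The closest earlier work is that of Hajebi and Spirkl~\cite{HS}. When an induced biclique is also excluded, they obtain bags of bounded independence number, from statements saying that a family of small sets either has well-separated members or has a hitting set of small independence number. We use statements of the same type. With bicliques allowed, our bags may contain large independent sets, and the main step is to find cheap hitting sets nonetheless (Lemma~\ref{lem:key}). We also use the path argument of Gy\'arf\'as~\cite{Gya}. The use of supersets of bags, with lexicographic tie-breaking, follows Abrishami et al.~\cite{ACPRT}.

\paragraph{Organization of the results.}
Section~\ref{sec:prelim} collects standard tools. Section~\ref{sec:cheap} defines cheap sets and gives general lemmas for building and using tree decompositions. Section~\ref{sec:path} combines them to prove Theorem~\ref{thm:path}. Section~\ref{sec:four} proves Theorem~\ref{thm:four} and depends only on Section~\ref{sec:prelim}.

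\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
We write $[q]=\{1,\dots,q\}$, and $\alpha(G)$ for the independence number of $G$. For a vertex set $X$, the set $N[X]$ consists of $X$ and its neighbors, and $N(X)=N[X]\setminus X$. Two disjoint sets are \emph{complete} if all edges between them are present, and \emph{anticomplete} if none is. A set is \emph{connected} if it is non-empty and induces a connected graph. A $d$-clique is a clique of size $d$. A path may have a single vertex.

A set \emph{hits} a family if it meets every member. When we take $m$ members of a family, \textbf{repetitions are allowed}.

A \emph{tree decomposition} $(T,\beta)$ of a graph assigns a \emph{bag} $\beta(z)$ of vertices to each node $z$ of a tree $T$. The nodes whose bags contain a vertex $v$ must form a non-empty subtree $T_v$, and $T_u$ must meet $T_v$ for every edge $uv$. By duplicating bags, we may assume that $T$ has maximum degree at most three.

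\subsection{Ramsey numbers and counting}
If $\alpha(G)\leqslant k$, then by Ramsey's theorem every set of $r(d):=\binom{k+d}{k}$ vertices contains a $d$-clique. Double counting gives the following.

\begin{observation}\label{obs:count}
Let some $d$-subsets of a set of size $x\geqslant r$ be marked. If every $r$-subset contains a marked set, then at least $\binom xd/\binom rd\geqslant(x/r)^d$ sets are marked.
\end{observation}

The K\H{o}v\'ari--S\'os--Tur\'an theorem~\cite{KST} says that a graph on $x$ vertices with no $K_{d,d}$ subgraph has $O_d(x^{2-1/d})$ edges. A family \emph{shatters} a set $A$ if every subset of $A$ is the intersection of $A$ with a member. By the Sauer--Shelah lemma~\cite{Sau,She}, a family of subsets of $[x]$ that shatters no set of size $\ell$ has at most $(x+1)^\ell$ members.

\subsection{Subtrees of a tree}
In a rooted tree, the \emph{top} of a subtree is its node closest to the root. If two subtrees meet, then both contain the deeper of their tops. Repeatedly selecting a subtree with deepest top proves both parts of the next lemma.

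\begin{lemma}[folklore]\label{lem:subtrees}
\begin{enumerate}
\item[(a)] A family of subtrees without $q$ pairwise disjoint members is hit by fewer than $q$ nodes.
\item[(b)] Given at most $q$ families, each containing $q$ pairwise disjoint subtrees, one can choose pairwise disjoint subtrees, one from each family.
\end{enumerate}
\end{lemma}

\begin{theorem}[Alon~\cite{Alon}]\label{thm:alon}
Consider a family of non-empty sets, each a union of at most $d$ subtrees of a given tree. If it does not have $m$ pairwise disjoint members, then it is hit by at most $2d^2m$ nodes.
\end{theorem}

\section{Tree decompositions with cheap bags}\label{sec:cheap}

In this section and the next, $\ell\geqslant2$ is fixed.

\subsection{Definition of the cheap sets}

\begin{definition}
Let $G$ be a graph. The family $\cZ_0$ consists of $\emptyset$, $V(G)$ and all singletons. The family $\cZ_{i+1}$ consists of the following sets, for all $Z,Z'\in\cZ_i$:
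\[
Z\cup Z',\qquad Z\cap Z',\qquad Z\setminus Z',\qquad N(Z),\qquad\text{every union of components of }G[Z].
\]
Given an independent set $S$, a set $Z$ is \emph{$i$-cheap} for $S$ if $Z\in\cZ_i$ and $|Z\cap S|\leqslant i$.
\end{definition}

Note that $\cZ_i\subseteq\cZ_{i+1}$, and that these families do not depend on $S$.

\begin{lemma}\label{lem:dp}
Fix $i$. Suppose that, for every independent set $S$, the graph $G$ has a tree decomposition in which each bag lies in a set that is $i$-cheap for $S$. Then, given only $G$ and $k$, one can solve \mis{} in time $2^{O(k)}n^{O(1)}$.
\end{lemma}

\begin{proof}
Give the $a$-th vertex weight $2^{n+1}+2^a$. Distinct sets have distinct weights, and larger sets are heavier. Let $S$ be the heaviest independent set, and let $(T,\beta)$ be a decomposition for $S$. We may assume that $T$ is rooted and has at most $2n+1$ nodes, that each node has at most two children, and that the root bag is empty.

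For a node $z$, let $V_z$ be the set of vertices that appear in bags below $z$ but not in $\beta(z)$, and let $S_z=S\cap V_z$. Take an $i$-cheap set containing $\beta(z)$, and delete from it the at most $i$ vertices of $S\setminus\beta(z)$ that it contains. Call the result $Z$, and put
\[
Y_z=(V_z\setminus Z)\setminus N(S\cap\beta(z)).
\]
The set $V_z\setminus Z$ is a union of components of $G-Z$, and $|S\cap\beta(z)|\leqslant i$. Hence $Y_z\in\cZ_{i'}$ for some $i'$ depending only on $i$. Moreover, $S\cap Y_z=S_z$, and $S\setminus S_z$ is anticomplete to $Y_z$. So any independent subset of $Y_z$ can replace $S_z$ in $S$. Thus $S_z$ is the heaviest independent subset of $Y_z$.

The algorithm first lists $\cZ_0,\dots,\cZ_{i'}$. If it meets a set inducing at least $k$ components, it has found a solution. Otherwise $|\cZ_{j+1}|\leqslant3|\cZ_j|^2+(2^k+1)|\cZ_j|$ for all $j<i'$, so $|\cZ_{i'}|\leqslant2^{O(k)}n^{O(1)}$.

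It then stores an independent set $b(Y)\subseteq Y$ for each $Y\in\cZ_{i'}$, initially empty. In one round, it tries all $Y,Y',Y''\in\cZ_{i'}$ and all sets $J$ of at most $2i$ vertices. Whenever $b(Y')\cup b(Y'')\cup J$ is an independent subset of $Y$ heavier than $b(Y)$, it becomes the new $b(Y)$.

Each $S_z$ is the union of the sets $S_{z'}$ over the children $z'$ of $z$ and of at most $2i$ vertices from their bags. By induction, $b(Y_z)=S_z$ once the number of rounds reaches the height of $z$. After $2n+1$ rounds, the heaviest stored set is $S$.
\end{proof}

\subsection{From batches to tree decompositions}

\begin{definition}
Let $H$ be a graph and let $\cB$ be a family of vertex sets containing all singletons. Put $m_0=2\ell^3$. A \emph{batch} in a family $\cL$ of vertex sets consists of members $Q_1,\dots,Q_{m_0}$ of $\cL$ and a \emph{core} $B\in\cB$ such that $N_H[Q_a]\cap N_H[Q_b]\subseteq B$ for all $a\neq b$.

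The family $\cB$ is \emph{good} for $H$ if every family of connected sets of size at most $\ell$ has a batch or is hit by a member of $\cB$. We write $\cost(X)$ for the least number of members of $\cB$ that cover $X$.
\end{definition}

\begin{lemma}\label{lem:separate}
Let $\cB$ be good for a $P_\ell$-free graph $H$, and let $c=\ell(m_0^2+1)$. Let $R,W$ be disjoint vertex sets with $\cost(W)>c$. Then there are $y,y'\in W$, possibly equal, and a set $X\subseteq R$ of cost at most $c$ that meets every path of $H[R]$ from $N(y)$ to $N(y')$.
\end{lemma}

\begin{proof}
Suppose not. We choose fewer than $c$ batches one after another, so that the members of each batch avoid the cores of all earlier batches.

First, for $i=1,\dots,\ell$, choose a batch of single vertices $y_{i,1},\dots,y_{i,m_0}$ of $W$. This is possible, as otherwise $W$ is covered by the earlier cores and one more member of $\cB$. Next, for $i=1,\dots,\ell-1$ in this order, and for all $a,b\in[m_0]$, choose a batch of induced paths of $H[R]$ from $N(y_{i,a})$ to $N(y_{i+1,b})$. Such paths have fewer than $\ell$ vertices. So if this were impossible, the earlier cores and one more member of $\cB$ would hit them all, and would provide the set $X$.

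Now draw $a_1,\dots,a_\ell,e_1,\dots,e_{\ell-1}\in[m_0]$ uniformly and independently. Let $y_i=y_{i,a_i}$, and let $Q_i$ be the $e_i$-th path in the batch chosen for $(i,a_i,a_{i+1})$. Consider the events
\begin{itemize}
\item $y_j\in N[y_i]$, for $i<j$;
\item $Q_j$ meets $N[y_i]$, for $i\notin\{j,j+1\}$;
\item $Q_j$ meets $N[Q_i]$, for $i<j$.
\end{itemize}
A vertex outside the core of a batch lies in at most one of the $m_0$ closed neighborhoods of that batch. Fix all indices except $a_i$ in the first two cases, and all except $e_i$ in the third. This fixes $y_j$ or $Q_j$, and shows that each event has probability at most $\ell/m_0$. There are fewer than $2\ell^2$ events, so some outcome avoids them all.

For that outcome, a shortest path from $y_1$ to $y_\ell$ within $\{y_1,\dots,y_\ell\}\cup Q_1\cup\dots\cup Q_{\ell-1}$ passes through every $y_i$. It contains an induced $P_\ell$, a contradiction.
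\end{proof}

\begin{lemma}\label{lem:decomp}
If $\cB$ is good for a $P_\ell$-free graph $H$, then $H$ has a tree decomposition whose bags have cost at most $2c\ell$, where $c$ is as in Lemma~\ref{lem:separate}.
\end{lemma}

\begin{proof}
Call a connected set $R$ \emph{layered} if we can write $N(R)=W_1\cup W_2\cup\cdots$ so that, for every $j$,
\begin{enumerate}
\item[(i)] $\cost(W_j)\leqslant2c$, and
\item[(ii)] each $y\in W_j$ is an end of an induced path on at least $j$ vertices whose other vertices lie outside $N[R]$.
\end{enumerate}
By (ii), $W_j=\emptyset$ for $j\geqslant\ell$. We show by induction on $|R|$ that, for layered $R$, the graph $H[N[R]]$ has a decomposition of the required kind with a bag containing $N(R)$. This suffices, since every component of $H$ is layered.

If every $W_j$ has cost at most $c$, put $j=0$ and let $X$ consist of any one vertex of $R$. Otherwise, let $j$ be the largest index with $\cost(W_j)>c$. Apply Lemma~\ref{lem:separate} to $R$ and $W_j$ to get $y,y'$ and $X$, with $X$ inclusion-minimal. Here $X\ne\emptyset$, since $R$ is connected and contains neighbors of both $y$ and $y'$.

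We claim that each component $D$ of $H[R\setminus X]$ is layered. Add $X$ to $W_{j+1}$, and then intersect every layer with $N(D)$. Property (i) holds because $W_{j+1}$ had cost at most $c$. Property (ii) is inherited by the old vertices, and is trivial for $X$ when $j=0$.

So let $j\geqslant1$ and $x\in X\cap N(D)$. The set $D$ cannot contain both a neighbor of $y$ and a neighbor of $y'$. By symmetry, assume that it contains no neighbor of $y'$. By minimality of $X$, some path of $H[R]$ from $N(y')$ to $x$ meets $X$ only in $x$. Its other vertices, if any, lie in a component of $H[R\setminus X]$ containing a neighbor of $y'$, hence not in $D$. Thus there is an induced path from $y'$ to $x$ within $R\cup\{y'\}$ whose only vertex in $N[D]$ is $x$. Prefix it with the path given by (ii) for $y'$. The result is induced and has at least $j+1$ vertices, which proves the claim.

Create a node with bag $N(R)\cup X$, of cost at most $2c(\ell-1)+c$. For each $D$, join it to a node whose bag contains $N(D)$ in the decomposition given by induction.
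\end{proof}

\subsection{Adding an independent set}

The next lemma will let us add an independent set to a graph that is already decomposed. Its proof follows the scheme of Alon and Kleitman~\cite{AK}: find a fractional hitting set, then round it. For the rounding we adapt the double sampling proof of the $\varepsilon$-net theorem~\cite{HW}.

\begin{lemma}\label{lem:roots}
Let $H$ be a $P_\ell$-free graph whose vertex set is partitioned into $F$ and an independent set $I$. Let $(T,\beta)$ be a tree decomposition of $H[F]$. For $Q\subseteq V(H)$, put
\[
E(Q)=(N_H[Q]\cap I)\cup\bigcup_{v\in Q\cap F}V(T_v).
\]
Let $\cL$ be a family of connected sets of size at most $\ell$. Then either $m_0$ members have pairwise disjoint sets $E(Q)$, or $\{E(Q):Q\in\cL\}$ is hit by $O_\ell(1)$ elements of $I\cup V(T)$.
\end{lemma}

\begin{proof}
Assume that $\cL\neq\emptyset$ and that the first outcome fails. Root $T$. Recall that vertices of $F$ with disjoint subtrees are distinct and non-adjacent.

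\medskip\noindent\emph{A fractional hitting set.}
Choose $g$ so that every edge-coloring of $K_g$ with $\ell^2+1$ colors has a monochromatic $m_0$-clique, and put $\varepsilon=1/(2\ell g^3)$. Suppose that, under some probability distribution on $\cL$, each element belongs to $E(Q)$ with probability at most $\varepsilon$.

Draw $Q_1,\dots,Q_g$ independently. The \emph{marks} of $Q_a$ are the vertices of $Q_a\cap I$ and the tops of the subtrees $T_v$ with $v\in Q_a\cap F$. If $E(Q_a)\cap E(Q_b)$ meets $I$, let $s_{ab}$ be its first element of $I$, in a fixed order. Since $\ell\varepsilon g^2+\varepsilon g^3<1$, there is an outcome in which, for all distinct $a,b,e$, no mark of $Q_a$ lies in $E(Q_b)$ and $s_{ab}\notin E(Q_e)$. In this outcome, subtrees coming from different members are disjoint. Also $s_{ab}\notin Q_a\cup Q_b$, so $s_{ab}$ has a neighbor in $Q_a\cap F$ and one in $Q_b\cap F$.

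Number the vertices of each $Q_a$. Color a pair $a<b$ with $0$ if $E(Q_a)\cap E(Q_b)=\emptyset$, and otherwise with the numbers of these two neighbors. Take a monochromatic set of $m_0\geqslant2\ell$ indices. Its color is not $0$, by assumption. Its first $\ell$ indices $a$ and its last $\ell$ indices $b$ give pairwise non-adjacent vertices $v_a\in Q_a$ and $v_b\in Q_b$, among which $s_{ab}$ is adjacent to exactly $v_a$ and $v_b$. This is an induced subdivision of $K_{\ell,\ell}$, which contains an induced $P_\ell$.

So no such distribution exists. By the minimax theorem, there is a probability distribution $\pi$ on $I\cup V(T)$ with $\pi(E(Q))\geqslant\varepsilon$ for all $Q\in\cL$. Put $\delta=\varepsilon/(2\ell)$. Every member contains one of the following:
\begin{itemize}
\item a vertex $v\in I$ with $\pi(v)\geqslant\delta$;
\item a vertex $v\in F$ with $\pi(V(T_v))\geqslant\delta$;
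\item a vertex of $L:=\{v\in F:\pi(N(v)\cap I)\geqslant\delta\}$.
\end{itemize}
There are at most $1/\delta$ vertices of the first kind. The subtrees of the second kind are hit by at most $1/\delta$ nodes, by Lemma~\ref{lem:subtrees}(a). It remains to hit $E(\{v\})$ for all $v\in L$.

\medskip\noindent\emph{Rounding.}
Choose $q\geqslant16/\delta$ with $(2q+1)^\ell\,2^{-\delta q/2}<1/2$, and draw $x_1,\dots,x_{2q}$ independently from $\pi$. The \emph{pattern} of $v\in F$ is $\{a\in[2q]:x_a\in N(v)\cap I\}$. A subset of $[2q]$ is \emph{rich} if it is the pattern of $\ell$ vertices with pairwise disjoint subtrees. It is \emph{skew} if it avoids $[q]$ and has at least $\delta q/2$ elements.

The rich sets do not shatter $\ell$ indices. Otherwise these indices would correspond to distinct vertices $s_1,\dots,s_\ell\in I$. Lemma~\ref{lem:subtrees}(b) would give pairwise non-adjacent $v_1,\dots,v_{\ell-1}$, with $v_a$ adjacent to exactly $s_a$ and $s_{a+1}$ among them, and hence an induced $P_\ell$. So there are at most $(2q+1)^\ell$ rich sets.

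Swap $x_a$ and $x_{q+a}$ with probability $1/2$, independently for each $a\in[q]$. This preserves the distribution of the sample, and turns a given rich set into a skew one with probability at most $2^{-\delta q/2}$. Hence the probability that some rich set is skew is less than $1/2$. Fix $x_1,\dots,x_q$ so that the conditional probability is also less than $1/2$.

Let $L'$ consist of the vertices of $L$ with no neighbor among $x_1,\dots,x_q$. Suppose that $\ell2^{q+1}$ of them have pairwise disjoint subtrees. By Chebyshev's inequality, each has a skew pattern with probability at least $1-4/(\delta q)\geqslant3/4$. By Markov's inequality, with probability at least $1/2$, at least half of them do. There are at most $2^q$ skew sets, so in that event one of them is rich. This contradicts the choice of $x_1,\dots,x_q$.

By Lemma~\ref{lem:subtrees}(a), the subtrees of $L'$ are thus hit by fewer than $\ell2^{q+1}$ nodes. Together with $x_1,\dots,x_q$, these nodes hit $E(\{v\})$ for all $v\in L$.
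\end{proof}

\subsection{Summary and usage}
By Lemmas~\ref{lem:dp} and~\ref{lem:decomp}, Theorem~\ref{thm:path} follows if the cheap sets form a good family. Batches are easy to recognize: if $Q_1,\dots,Q_{m_0}$ are small and the sets $N[Q_a]\cap S$ are pairwise disjoint, then $\bigcup_{a\ne b}(N[Q_a]\cap N[Q_b])$ avoids $S$ and is a cheap core. What remains is to find a cheap hitting set for a family that has no such members.

\section{FPT algorithm in $P_\ell$-free graphs}\label{sec:path}

Fix a $P_\ell$-free graph $G$ and an independent set $S$. In this section ``cheap'' always refers to $G$ and $S$, and neighborhoods are taken in $G$ unless a subscript says otherwise.

\begin{theorem}\label{thm:structure}
There is an integer $i$, depending only on $\ell$, such that $G$ has a tree decomposition in which each bag lies in an $i$-cheap set.
\end{theorem}

We first prove a rooted version, by induction on the length of the induced paths that start at the roots.

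\begin{definition}
A \emph{frame} is a pair $(F,I)$ with $F\subseteq V(G)$ and $I\subseteq S\setminus F$. It has \emph{depth at most $r$} if every induced path that starts in $I$ and has all its other vertices in $F$ has at most $r$ vertices.

A set $X\subseteq F\cup I$ is \emph{$i$-negligible} in the frame if some $i$-cheap set meets every path of $G[F\cup I]$ from $X$ to $I$. The frame is \emph{$i$-tame} if $G[F\cup I]$ has a tree decomposition whose bags are $i$-negligible.
\end{definition}

Within a proof, we omit the index $i$ when it is bounded in terms of $\ell$ and of the integer parameters of the statement. With this convention, singletons and the sets $N[s]$ with $s\in S$ are cheap. A subset of $F\cup I$ that lies in a cheap set is negligible. Both notions are preserved by a bounded number of unions.

\paragraph{Hitting sets from tame frames.}
The next lemma is the heart of the proof. It is also the only place in this section where the operation ``union of components'' is used.

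\begin{lemma}\label{lem:key}
For all $i,m$ there is an $i'$ with the following property. Let $F\in\cZ_i$, and let $\cL$ be a family of connected subsets of $F$ of size at most $2\ell$. Define the \emph{trace} of $Q\in\cL$ as $\tr(Q)=N[Q]\cap F\cap S$. Suppose that for each $Q\in\cL$ there is a set $\sigma_Q\subseteq S\setminus F$ of size at most one such that the frame
\[
\bigl(F\setminus N[Q\cup\sigma_Q],\ \tr(Q)\bigr)
\]
is $i$-tame. Then $\cL$ has $m$ members with pairwise disjoint traces, or is hit by an $i'$-cheap set.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=1$ being trivial. Let $m\geqslant2$. Assume that $\cL\ne\emptyset$ and that no $m$ members have pairwise disjoint traces.

\medskip\noindent\emph{Choosing two members.}
Let $X\subseteq S\cap F$ be inclusion-minimal such that no $m$ members have pairwise disjoint sets $\tr(Q)\cap X$. Since repetitions are allowed, $X\ne\emptyset$. Pick $x\in X$. By minimality, there are $m\geqslant2$ members whose traces are pairwise disjoint on $X\setminus\{x\}$. Let $Q_1,Q_2$ be the first two. For $h\in\{1,2\}$, put
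\[
F_h=F\setminus N[Q_h\cup\sigma_{Q_h}],\qquad A_h=F\cap N[Q_h],\qquad I_h=S\cap A_h=\tr(Q_h).
\]
We have $S\cap F\subseteq F_h\cup I_h$, and therefore $X\setminus\{x\}\subseteq F_1\cup F_2$.

Among the members whose trace avoids $I_h$, no $m-1$ have pairwise disjoint traces. By induction they are hit by a cheap set, and we discard them, for $h=1,2$. We also discard the members that meet the cheap set $N[\{x\}\cup\sigma_{Q_1}\cup\sigma_{Q_2}]$. Each remaining member $Q$ satisfies, for $h=1,2$,
\begin{equation}\label{eq:remaining}
x\notin\tr(Q),\qquad Q\cup\tr(Q)\subseteq F_h\cup A_h,\qquad \tr(Q)\cap I_h\neq\emptyset.
\end{equation}

\noindent\emph{Reducing to one node of a tree.}
Let $(T^h,\beta_h)$ be a decomposition showing that $(F_h,I_h)$ is tame, where $T^h$ has maximum degree at most three. For $s\in S\cap F_h$, fix a node $p_h(s)$ whose bag contains $s$. For a vertex $y$, let $T^h(y)$ be the smallest subtree, possibly empty, that contains $p_h(s)$ for all $s\in N[y]\cap S\cap F_h$. Join $T^1$ and $T^2$ by an edge, and put
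\[
T(Q)=\bigcup_{y\in Q}\bigl(T^1(y)\cup T^2(y)\bigr).
\]
This is a union of at most $4\ell$ subtrees. If the traces of two remaining members share a vertex $s\in X$, then $s\in F_h$ for some $h$, and their sets $T(Q)$ share $p_h(s)$. So no $m$ remaining members have pairwise disjoint sets $T(Q)$; in particular, none of these sets is empty. By Theorem~\ref{thm:alon}, they are hit by at most $32\ell^2m$ nodes.

It now suffices to find, for one node $z$ of $T^h$, a cheap set that meets every remaining member $Q$ with $z\in T(Q)$.

\medskip\noindent\emph{The cheap set at $z$.}
Let $Z$ be a cheap set that meets all paths of $H=G[F_h\cup I_h]$ from $\beta_h(z)$ to $I_h$. Let $Y_0$ be the union of the components of $H-Z$ that avoid $I_h$. Every other component avoids $\beta_h(z)$, so all the bags meeting it lie in a single component of $T^h-z$. Number the components of $T^h-z$ with distinct numbers from $\{1,2,3\}$. Let $Y_a$ be the set of vertices of $F_h$ in the components of $H-Z$ assigned in this way to number $a$.

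Each of $Y_0,\dots,Y_3$ is a union of components of $G[F_h\setminus Z]$. Hence
\[
Z'=A_h\cap\Bigl(N(Y_0)\cup\bigcup_{1\leqslant a<b\leqslant3}\bigl(N(Y_a)\cap N(Y_b)\bigr)\Bigr)
\]
belongs to $\cZ_j$ for a bounded $j$. If $s\in I_h\setminus Z$, then all neighbors of $s$ in $F_h\setminus Z$ lie in its own component of $H-Z$, so $s\notin Z'$. Thus $Z'\cap S\subseteq Z$, and
\[
Z^*=Z\cup Z'\cup N[Z\cap S]
\]
is cheap.

Suppose that a remaining member $Q$ avoids $Z^*$, and that $z\in T^h(y)$ for some $y\in Q$. Then the connected set $Q\cup\tr(Q)$ avoids $Z\cup Z'$. By~\eqref{eq:remaining}, it lies in $F_h\cup A_h$ and meets $I_h$. All vertices of $N(Y_0)$ in $F_h\cup A_h$ belong to $Z\cup Z'$, so $Q\cup\tr(Q)$ avoids $Y_0$.

Hence every $s\in N[y]\cap S\cap F_h$ lies in some $Y_a$ with $a\geqslant1$, and then $p_h(s)$ lies in component $a$ of $T^h-z$. Since $z\in T^h(y)$, the set $N[y]$ meets two of $Y_1,Y_2,Y_3$. If $y\in F_h$, then $y$ joins two components of $H-Z$. If $y\in A_h$, then $y\in Z'$. Both are impossible, so $Z^*$ is the required set.
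\end{proof}

\paragraph{Induction on the depth.}
We now show that the frames needed in Lemma~\ref{lem:key} are tame.

\begin{lemma}\label{lem:tame}
For all $r,i$ there is an $i'$ such that every frame $(F,I)$ of depth at most $r$ with $F\in\cZ_i$ is $i'$-tame.
\end{lemma}

\begin{proof}
We use induction on $r$, for all $i$ at once. Put $H=G[F\cup I]$. If $r=1$, then $F$ is anticomplete to $I$, so $F$ is negligible. We can then take as bags $F$ and the singletons of $I$. Now let $r\geqslant2$.

\medskip\noindent\emph{Step 1: the negligible subsets of $F$ form a good family for $G[F]$.}
Let $\cL$ be a family of connected subsets of $F$ of size at most $\ell$. Let $\cL^+$ consist of the connected subsets of $F$ of size at most $2\ell$ that contain a member of $\cL$ and have a neighbor in $I$. For $Q\in\cL^+$, choose such a neighbor $s$, and put $\sigma_Q=\{s\}$ and $F'=F\setminus N[Q\cup\{s\}]$.

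We check that $(F',\tr(Q))$ has depth at most $r-1$. A vertex of $\tr(Q)\cap Q$ has no neighbor in $F'$. For $x\in\tr(Q)\setminus Q$, there is an induced path from $s$ to $x$ with interior in $Q$. Any induced path from $x$ into $F'$ extends it to an induced path from $s$ into $F$, and so has at most $r-1$ vertices.

Since $F'\in\cZ_j$ for a bounded $j$, this frame is tame by induction. Apply Lemma~\ref{lem:key} to $\cL^+$ with $m=m_0$. If $Q_1,\dots,Q_{m_0}\in\cL^+$ have pairwise disjoint traces, then
\[
F\cap\bigcup_{a\ne b}\bigl(N[Q_a]\cap N[Q_b]\bigr)
\]
avoids $S$ and is cheap. Members of $\cL$ contained in the sets $Q_a$ form a batch with this core.

Otherwise, a cheap set $Z$ hits $\cL^+$. Let $B$ consist of the vertices $v\in F$ such that $Z$ meets every path of $H$ from $v$ to $I$. Then $B$ is negligible and contains $Z\cap F$. Suppose that some $Q\in\cL$ avoids $B$. A shortest path from $Q$ to $I$ in $H-Z$ has fewer than $\ell$ vertices, all in $F$ except the last. Adding those in $F$ to $Q$ gives a member of $\cL^+$ that avoids $Z$, a contradiction. So $B$ hits $\cL$, which completes Step 1.

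By Lemma~\ref{lem:decomp}, $G[F]$ has a tree decomposition $(T,\beta)$ whose bags are negligible in $(F,I)$.

\medskip\noindent\emph{Step 2: the negligible sets, with a larger index, form a good family for $H$.}
Let $\cL$ be a family of connected subsets of $V(H)$ of size at most $\ell$, and apply Lemma~\ref{lem:roots} with $(T,\beta)$. Suppose first that a bounded number of nodes $z$ and vertices $s\in I$ hit all sets $E(Q)$. Then the union of the corresponding sets $\beta(z)$ and $N_H[s]$ is negligible and hits $\cL$.

Otherwise, there are members $Q_1,\dots,Q_{m_0}$ with pairwise disjoint sets $E(Q_a)$. For $a\ne b$, $v\in Q_a\cap F$ and $v'\in Q_b\cap F$, let $z_{vv'}$ be the node of $T_v$ closest to $T_{v'}$. Let $B$ be the union of all bags $\beta(z_{vv'})$ and of $N_H[I\cap\bigcup_aQ_a]$. This set is negligible.

Consider $u\in N_H[Q_a]\cap N_H[Q_b]$ with $a\ne b$. Then $u\notin I$, since $E(Q_a)$ and $E(Q_b)$ are disjoint. Either $u$ has a neighbor in $I\cap(Q_a\cup Q_b)$, or $T_u$ meets both $T_v$ and $T_{v'}$ for some $v,v'$ as above and hence contains $z_{vv'}$. In both cases $u\in B$, so we have a batch with core $B$.

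A second application of Lemma~\ref{lem:decomp} shows that $(F,I)$ is tame.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:structure} and~\ref{thm:path}]
Let $\cL$ be a family of connected subsets of $V(G)$ of size at most $\ell$. Every frame has depth at most $\ell-1$. So, by Lemma~\ref{lem:tame}, we may apply Lemma~\ref{lem:key} with $F=V(G)$, $m=m_0$ and all $\sigma_Q$ empty. Either a cheap set hits $\cL$, or $m_0$ members have pairwise disjoint traces. In the latter case they form a batch with the cheap core $\bigcup_{a\ne b}(N[Q_a]\cap N[Q_b])$.

Thus the cheap sets form a good family for $G$, and Lemma~\ref{lem:decomp} gives Theorem~\ref{thm:structure}. As $S$ was arbitrary, Lemma~\ref{lem:dp} gives Theorem~\ref{thm:path}.
\end{proof}

\section{FPT algorithm in $P(t,t,t,t)$-free graphs}\label{sec:four}

We now prove Theorem~\ref{thm:four}. Let $G$ be $P(t,t,t,t)$-free. We may assume $\alpha(G)\leqslant k$: insert the vertices one at a time, solve each intermediate graph, and stop at the first success. The notations $O_k$ and $\Omega_k$ hide computable functions of $k$ and $t$.

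We describe a procedure $\Solve(W,j)$, for $W\subseteq V(G)$ and $j\leqslant k$, that finds an independent set of size $j$ in $W$ if there is one. Throughout, $n=|W|$, neighborhoods are taken in $G[W]$, and $\gamma=1/(16t)$.

The clique collections and the treatment of sparse cuts below come from~\cite{BBTW}. Their treatment of dense cuts needs each vertex on one side to have $O_k(1)$ non-neighbors on the other side. Here we only know that certain $t$-cliques are not anticomplete. We compensate with a counting bound, and by choosing the collection so that one side of the cut is polynomially large.

\paragraph{Dense and sparse cuts.}
Disjoint sets $A,M\subseteq W$ form a \emph{dense pair} if they come with partitions into $O_k(1)$ parts such that no $t$-clique within a part of $A$ is anticomplete to a $t$-clique within a part of $M$. The definition is symmetric, and either set may be empty.

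\begin{lemma}\label{lem:dense}
Let $(A,M)$ be a dense pair. There is $x_0=O_k(1)$ such that the family $\cI$ of non-empty sets $I\subseteq A$ with $|M\setminus N(I)|\geqslant x_0$ satisfies
\[
\sum_{I\in\cI}|M\setminus N(I)|^t=O_k(|M|^t).
\]
Moreover, $\cI$ can be listed in time $O_k(n^{t+2})$.
\end{lemma}

\begin{proof}
Call a $t$-clique within a part of $M$ a \emph{witness}. Choose $x_0$ so that any $x_0$ vertices of $M$ contain a witness. Each part of $A$ has fewer than $r(t)$ vertices anticomplete to a given witness. So each witness is anticomplete to $O_k(1)$ sets $I$, and listing these sets over all witnesses finds $\cI$. By Observation~\ref{obs:count}, each $I\in\cI$ is anticomplete to at least $(|M\setminus N(I)|/x_0)^t$ witnesses. The bound follows by double counting.
\end{proof}

Call $U\subseteq W$ \emph{reducible} if, for $2\leqslant j\leqslant k$, we can carry out $\Solve(U,j)$ using $O_k(n^2)$ time and $O_k(1)$ calls $\Solve(U',j')$ with $U'\subseteq U$ and $j'<j$. The next lemma is the reduction for weakly connected graphs of~\cite{BBTW}. We include its proof for completeness.

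\begin{lemma}\label{lem:sparse}
For $d=O_k(1)$ there is $s=s(k,d)$ with the following property. Suppose that $U$ is given with a partition $(M_1,M_2,R)$ such that $|R|=O_k(1)$, $|M_1|,|M_2|\geqslant s$, and the edges between $M_1$ and $M_2$ contain no $K_{d,d}$. Then $U$ is reducible.
\end{lemma}

\begin{proof}
By the K\H{o}v\'ari--S\'os--Tur\'an theorem, we can choose $s$ so that a graph on at most $2sk$ vertices with no $K_{d,d}$ subgraph has fewer than $s^2$ edges. For each $a\in[j-1]$, greedily extract up to $s$ disjoint independent sets of size $a$ from $M_1$, and up to $s$ disjoint independent sets of size $j-a$ from $M_2$. If both extractions reach $s$ for some $a$, then two of the sets, one on each side, are anticomplete and form a solution.

Otherwise, let $R'$ consist of $R$ and all extracted vertices. Suppose that a solution $S$ avoids $R'$. If $S$ meets both sides, then both extractions reach $s$ for $a=|S\cap M_1|$. If $S\subseteq M_2$, they do so for $a=1$, and if $S\subseteq M_1$, for $a=j-1$. Hence every solution meets $R'$, and we branch on its $O_k(1)$ vertices.
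\end{proof}

\paragraph{Structure around a clique collection.}
A \emph{collection} consists of at least two pairwise anticomplete cliques in $W$, each of size at least $4t$. Its \emph{cells} are the classes of the other vertices of $W$ that have the same neighbors in these cliques. A cell \emph{sees} a clique $K$ of the collection if its vertices are adjacent to more than half of $K$.

\begin{lemma}\label{lem:cells}
Let $K,K'$ be distinct cliques of a collection. Let $P,P'$ be cells containing $t$-cliques, where $P$ sees $K$ but not $K'$.
\begin{enumerate}
\item[(a)] The cell $P$ has fewer than $t$ neighbors in $K'$.
\item[(b)] If $P'$ sees both $K$ and $K'$, no $t$-clique of $P$ is anticomplete to a $t$-clique of $P'$.
\item[(c)] If $P'$ sees $K'$ but not $K$, no $t$-clique of $P$ is complete to a $t$-clique of $P'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a cell that contains a $t$-clique and sees one of the two cliques. In the other clique, it has fewer than $t$ neighbors or fewer than $t$ non-neighbors. Otherwise $t$ of those non-neighbors, $t$ of those neighbors, a $t$-clique of the cell, and $t$ neighbors in the clique it sees induce $P(t,t,t,t)$. This gives (a).

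In (b) and (c), it follows that $K'$ contains a $t$-clique $C'$ complete to $P'$ and anticomplete to $P$. Let $D\subseteq P$ and $D'\subseteq P'$ be $t$-cliques violating the statement. In (b), $P'$ has fewer than $t$ non-neighbors in $K$, so some $t$-clique $C\subseteq K$ is complete to both cells. Then $D,C,D',C'$ induce $P(t,t,t,t)$. In (c), $P'$ has fewer than $t$ neighbors in $K$, so some $t$-clique $C\subseteq K$ is complete to $P$ and anticomplete to $P'$. Then $C,D,D',C'$ induce $P(t,t,t,t)$.
\end{proof}

\paragraph{Building the clique collection.}
The first clique comes from a standard averaging argument.

\begin{lemma}\label{lem:average}
Let $L\subseteq W$ be a set of at least $2r(d)/p$ vertices, each with at least $pn$ non-neighbors. Then some $d$-clique of $L$ is anticomplete to at least $\frac12(p/r(d))^d\,n$ vertices.
\end{lemma}

\begin{proof}
The average of $x_v=|L\setminus N[v]|$ over $v\in W$ is at least $p|L|$. By Observation~\ref{obs:count}, $v$ is anticomplete to at least $(x_v/r(d))^d-1$ of the $d$-cliques of $L$. By convexity, these numbers sum to at least $\frac n2(p|L|/r(d))^d$. There are at most $|L|^d$ such cliques.
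\end{proof}

\begin{lemma}\label{lem:partition}
Suppose that $n$ is large enough in terms of $k$ and $t$, and that every vertex of $W$ has at least $n^{1-\gamma}$ non-neighbors. In time $O_k(n^{4t+2})$ one can find a partition $(A,M,R)$ of $W$ such that
\begin{itemize}
\item $(A,M)$ is a dense pair;
\item $|M|\geqslant\sqrt n/2$ and $|R|\leqslant\min(|M|,n^{1-\gamma})$;
\item $M\cup R$ is reducible, or $|M|\leqslant n/8$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\lambda=2^k\cdot4kt$.

\medskip\noindent\emph{Case 1: we are given a $\lambda$-clique anticomplete to at least $\sqrt n$ vertices.}
Find a second $\lambda$-clique among those vertices, and start with the collection formed by the two cliques. Put $d=2^{k\lambda}r(t)$. Call a cell \emph{big} if it has at least $\max(r(\lambda),r(t4^t),s(k,d))$ vertices.

While some big cell sees no clique, delete its neighbors from every clique, add a $\lambda$-clique of that cell to the collection, and recompute the cells. Each round keeps at least half of every clique. Since $\alpha(G)\leqslant k$, there are never more than $k$ cliques. So the process stops with cliques of size at least $4kt$ and with at most $2^{k\lambda}$ cells.

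Let $A$ be the union of the big cells that see all cliques, $M$ the union of the other big cells, and $R$ the rest of $W$. Then $|R|=O_k(1)$. The vertices anticomplete to the initial clique lie in $M\cup R$, which gives the size bounds. By Lemma~\ref{lem:cells}(b), $(A,M)$ is a dense pair.

We show that $M\cup R$ is reducible. For a big cell $P$, let $\Pi(P)\neq\emptyset$ be the set of cliques that it sees. Any two such sets are nested or disjoint. Indeed, otherwise parts (b) and (c) of Lemma~\ref{lem:cells} both apply to the two cells. But a $t4^t$-clique of one cell has $t$ vertices with the same neighbors in a $2t$-clique of the other, and this yields a complete or an anticomplete pair of $t$-cliques.

Let $\Pi$ be maximal among the sets $\Pi(P)$ with $P\subseteq M$. Let $M_1$ be the union of the cells $P\subseteq M$ with $\Pi(P)\subseteq\Pi$, and let $M_2=M\setminus M_1$. The cells of $M_2$ see no clique of $\Pi$.

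Suppose that $M_2\ne\emptyset$. A $K_{d,d}$ between $M_1$ and $M_2$ would have, on each side, a $t$-clique within one cell, contrary to Lemma~\ref{lem:cells}(c). So Lemma~\ref{lem:sparse} applies.

Suppose that $M_2=\emptyset$. Take a clique $K\notin\Pi$ of the collection. By Lemma~\ref{lem:cells}(a), any set of at most $k$ vertices of $M$ is anticomplete to some vertex of $K\subseteq R$. So if $M\cup R$ contains a solution, it contains one that meets $R$, and we branch on $R$.

\medskip\noindent\emph{Case 2: the general case.}
Call a vertex \emph{low} if it has at most $n/(32t)$ non-neighbors. If at least half of the vertices are not low, apply Lemma~\ref{lem:average} to a set of $64t\,r(\lambda)$ of them. Exhaustive search in this set finds a $\lambda$-clique anticomplete to $\Omega_k(n)$ vertices, and we are in Case 1.

Otherwise, apply Lemma~\ref{lem:average} to the low vertices, with $p=n^{-\gamma}$ and clique size $4t$. We find a $4t$-clique $K$ of low vertices that is anticomplete to $\Omega_k(n^{3/4})$ vertices. Take a $2\lambda$-clique $K'$ among the latter, and consider the collection $\{K,K'\}$. If a cell of size at least $\sqrt n$ does not see $K'$, it is anticomplete to $\lambda$ vertices of $K'$, and we are again in Case 1.

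So assume that all cells of size at least $\sqrt n$ see $K'$. Let $A$ be the union of those that also see $K$, let $M$ be the union of the others, and let $R$ be the rest of $W$. By Lemma~\ref{lem:cells}(b), $(A,M)$ is a dense pair. We have $|R|=O_k(\sqrt n)$, and hence $|M|=\Omega_k(n^{3/4})$. Every vertex of $M$ has a non-neighbor in $K$, so $|M|\leqslant4t\cdot n/(32t)=n/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
If $j\leqslant1$, or if $n$ is below a suitable function of $k$ and $t$, we solve $(W,j)$ directly. If some vertex $v$ has fewer than $n^{1-\gamma}$ non-neighbors, we call $\Solve(W\setminus\{v\},j)$ and $\Solve(W\setminus N[v],j-1)$.

Otherwise, take $(A,M,R)$ from Lemma~\ref{lem:partition}, and define
\[
M_0=\{z\in M:|A\setminus N(z)|<n^{1-\gamma}\},\qquad
\cI'=\{I\subseteq A:I\neq\emptyset,\ |M\setminus N(I)|\geqslant n^{1-\gamma}\}.
\]
By Lemma~\ref{lem:dense}, $\cI'$ has $O_k(n^t)$ members and can be listed. The same lemma, with $A$ and $M$ exchanged, gives $|M\setminus M_0|=O_k(n^{\gamma t})=O_k(n^{1/16})$. So $|M_0|\geqslant|M|/2$. We solve the following instances.
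\begin{enumerate}
\item The instance $(W\setminus M_0,j)$.
\item The instance $(M\cup R,j)$, by a recursive call if $|M|\leqslant n/8$, and by reducibility otherwise.
\item The instances $((M\cup R)\setminus N(I),\,j-|I|)$, for all independent $I\in\cI'$ with $|I|\leqslant j$.
\item The instances $(W\setminus N[J],\,j-|J|)$, for all independent sets $J=I\cup\{y,z\}$ of size at most $j$ with $I\in\cI'\cup\{\emptyset\}$, $y\in A$, $z\in M_0$ and $|M\setminus N(I\cup\{y\})|<n^{1-\gamma}$.
\end{enumerate}

\noindent\emph{Correctness.}
A solution to any of these instances gives a solution in $W$. Conversely, let $S$ be a solution in $W$. If $S$ avoids $M_0$ or $A$, then item 1 or item 2 succeeds. If $S\cap A\in\cI'$, item 3 succeeds. In the remaining case, take a minimal non-empty subset of $S\cap A$ that is anticomplete to fewer than $n^{1-\gamma}$ vertices of $M$. Write it as $I\cup\{y\}$ with $y\notin I$. Then $I\in\cI'\cup\{\emptyset\}$, and item 4 succeeds with any $z\in S\cap M_0$.

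\medskip\noindent\emph{Running time.}
Put $e=16t(t+3)$, so that $\gamma e=t+3$. We show, by induction on $j$ and then on $n$, that the time is at most $f_jn^e$, for non-decreasing numbers $1\leqslant f_j=O_k(1)$. Let $x$ be the number of vertices deleted in the first call. Thus $x=1$ when we branch on $v$, and $x=|M_0|\geqslant|M|/2$ otherwise. That call takes time at most
\[
f_j(n-x)^e\leqslant f_jn^e-f_j\,x\,n^{e-1}.
\]
We bound the other contributions.
\begin{itemize}
\item The work outside recursive calls, and the call on $W\setminus N[v]$, take time $O_k(f_{j-1}n^{e-1})$.
\item If $|M|\leqslant n/8$, item 2 takes time at most $f_j(2|M|)^e\leqslant4f_jx(n/4)^{e-1}\leqslant\frac12f_jxn^{e-1}$. Otherwise its calls take time $O_k(f_{j-1}|M|^e)$.
\item An instance of item 3 has at most $2|M\setminus N(I)|$ vertices, as $|R|\leqslant n^{1-\gamma}$. By Lemma~\ref{lem:dense} and since $e\geqslant t$, these instances take total time $O_k(f_{j-1}|M|^e)$.
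\item Item 4 has $O_k(n^{t+2})$ instances, each with at most $n^{1-\gamma}$ vertices in each of $A$, $M$ and $R$. They take total time $O_k(f_{j-1}n^{t+2+(1-\gamma)e})=O_k(f_{j-1}n^{e-1})$.
\end{itemize}
Since $|M|^e\leqslant2xn^{e-1}$, these contributions sum to at most $\bigl(\frac12f_j+O_k(f_{j-1})\bigr)xn^{e-1}$. Choosing $f_j/f_{j-1}$ large enough in terms of $k$ and $t$ completes the induction. With the initial insertion of the vertices, the total running time is $O_k(|V(G)|^{e+1})$.
\end{proof}

\end{document}
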